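\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\disk}{\mathbb{D}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dz}{\partial_z}
\newcommand{\db}{\partial_{\bar z}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\re}{Re}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[An Ashbaugh-Benguria inequality for the Dirac operator]
{An Ashbaugh-Benguria inequality for the Dirac operator\\ with infinite mass boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

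\begin{document}

\begin{abstract}
We prove that, among bounded and simply connected planar domains with $C^2$ boundary, disks are the only maximizers of the ratio of the first two positive eigenvalues of the massless Dirac operator with infinite mass boundary conditions. This is the relativistic counterpart of the Payne-P\'olya-Weinberger conjecture. The proof uses no symmetrization. It rests on a pointwise estimate for the first eigenfunction and on trial functions for the $\overline\partial$-Robin Laplacian obtained by solving a $\overline\partial$-equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Ashbaugh-Benguria inequality states that the first two eigenvalues of the Dirichlet Laplacian in a bounded domain $\Omega\subset\R^2$ satisfy
\begin{equation}\label{Eq:AB}
\frac{\Lambda_2(\Omega)}{\Lambda_1(\Omega)}\leq\frac{\Lambda_2(\disk)}{\Lambda_1(\disk)}=\frac{j_{1,1}^2}{j_{0,1}^2}.
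\end{equation}
We write $\disk$ for the unit disk and $j_{l,k}$ for the $k$-th positive zero of the Bessel function $J_l$. Payne, P\'olya, and Weinberger \cite{PPW} bounded this ratio by $3$ and conjectured \eqref{Eq:AB} in 1956, and Ashbaugh and Benguria \cite{AB} proved it thirty-five years later. The Faber-Krahn and Payne-Weinberger inequalities compare an eigenvalue with the area and the perimeter. In contrast, \eqref{Eq:AB} contains no geometric quantity: it is a constraint on the spectrum itself, and its equality case identifies a disk from two eigenvalues.

\subsection{The setting and main result}

This paper establishes the analogue of \eqref{Eq:AB} for the basic model of a graphene quantum dot. Let $\Omega\subset\R^2\equiv\C$ be a bounded domain with $C^2$ boundary and outward unit normal $\nu=\nu_1+i\nu_2$. The massless Dirac operator with infinite mass boundary conditions is
\[
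\D_\Omega:=\begin{pmatrix}0&-2i\dz\\-2i\db&0\end{pmatrix},\qquad
\mathrm{Dom}(\D_\Omega):=\big\{(\psi_1,\psi_2)\in H^1(\Omega;\C^2):\ \psi_2=i\nu\psi_1\text{ on }\partial\Omega\big\},
\]
where $\dz=\frac12(\partial_1-i\partial_2)$ and $\db=\frac12(\partial_1+i\partial_2)$. It is self-adjoint, and its spectrum is discrete, symmetric, and does not contain $0$; see \cite{BFSV1,BFSV2}. We denote by $\lambda_1(\Omega)\leq\lambda_2(\Omega)\leq\dots$ its positive eigenvalues, repeated according to multiplicity. For $\Omega=\disk$ these are the positive roots of the equations $J_l=J_{l+1}$ with $l\in\mathbb Z$. The two smallest ones correspond to $l=0$ and $l=1$, and we set
\[
R:=\lambda_1(\disk)=1.434695\ldots,\qquad S:=\lambda_2(\disk)=2.629874\ldots,\qquad \kappa:=S/R=1.83305\ldots
\]

Much is now known about $\lambda_1(\Omega)$ for simply connected domains. A lower bound in terms of the area was found in \cite{BFSV2}. The sharp Faber-Krahn inequality, conjectured in \cite{ABLO}, has recently been proved by Ammari and Qiu \cite{AQ}. Upper bounds that are attained by the disk were obtained in \cite{ABLO} and by Duran, Mas, and Sanz-Perela in \cite{DMS2}, whose Payne-Weinberger inequality was the starting point of the present work.

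For the ratio $\lambda_2/\lambda_1$ the evidence has been numerical. Antunes, Bento, and Krej\v{c}i\v{r}\'ik \cite{ABK} studied it by shape optimization, allowing also for a mass term, and proposed a relativistic version of \eqref{Eq:AB}. We are not aware of any earlier bound for this ratio, sharp or not, that is independent of the domain. Our main result gives the optimal one.

\begin{theorem}\label{Thm:main}
Every bounded simply connected domain $\Omega\subset\R^2$ with $C^2$ boundary satisfies
\begin{equation}\label{Eq:main}
\frac{\lambda_2(\Omega)}{\lambda_1(\Omega)}\leq\frac{\lambda_2(\disk)}{\lambda_1(\disk)}.
\end{equation}
Equality holds if and only if $\Omega$ is a disk.
\end{theorem}

We comment on a consequence of the theorem and on its hypotheses.

\begin{remark}
By \eqref{Eq:main}, an upper bound for $\lambda_1$ that is attained by disks gives an upper bound for $\lambda_2$ that is attained by disks. For example, \cite[Theorem 1.1]{DMS2} yields
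\[
\sqrt{|\Omega|}\,\lambda_2(\Omega)-\sqrt\pi\,\lambda_2(\disk)\leq\kappa\,C_{0,0}\bigg(\frac{|\partial\Omega|}{\sqrt{4\pi|\Omega|}}-1\bigg),
\]
where $C_{0,0}$ is the constant in the corresponding inequality for $\lambda_1$.
\end{remark}

\begin{remark}
If a mass $m>0$ is added to the operator, the ratio is no longer scale invariant, and one may compare $\Omega$ with the disk of the same area. This comparison cannot hold for every $m$. Indeed, in the nonrelativistic limit $m\uparrow+\infty$ one has $\lambda_k^2-m^2\to\Lambda_k$, and hence $\lambda_2/\lambda_1=1+(\Lambda_2-\Lambda_1)/(2m^2)+o(m^{-2})$. For unit area, the gap $\Lambda_2-\Lambda_1$ equals $3\pi^2>29$ for the square and $\pi(j_{1,1}^2-j_{0,1}^2)<28$ for the disk. Thus a square with slightly rounded corners has a larger ratio than the disk when $m$ is large. We do not treat here small positive masses, other quantum dot boundary conditions, or domains with holes.
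\end{remark}

We now outline the argument. The proof of \eqref{Eq:AB} multiplies the ground state by explicit functions and then rearranges it. Here the ground state is a pair $(u,v)$ of complex functions that do not vanish on $\partial\Omega$, and we proceed differently. As in \cite{ABLO,DMS1,DMS2}, an upper bound for a Dirac eigenvalue is deduced from trial functions for the $\overline\partial$-Robin Laplacian. We define ours by prescribing $\db\log\varphi$, so their modulus is not explicit. However, the inequality $e^x\geq1+x$ replaces $|\varphi|^2$ by $\log|\varphi|^2$, which can be integrated exactly against suitable weights. These weights are built from the stream function $h$ of the Dirac current, and they are nonnegative because of a pointwise estimate that implies $|v|\leq|u|$. In this way \eqref{Eq:main} is reduced to the sign of an integral involving only $h$, $|u|$, and $|v|$. After adding several integral relations, with multipliers chosen so that nothing is lost for the disk, the integrand becomes nonnegative.

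The use of the stream function in this problem is due to Ammari and Qiu \cite{AQ}. They proved, for smooth domains, that $\lambda_1$ is simple and that $u$ has no zeros. We borrow their identity \eqref{Eq:ground} and their continuation from the disk.

Section \ref{Sec:pointwise} contains the pointwise estimate and Section \ref{Sec:relations} the integral relations. The trial functions are constructed in Section \ref{Sec:trial}, and Theorem \ref{Thm:main} is proved in Section \ref{Sec:proof}.

\section{A pointwise estimate for the first eigenfunction}\label{Sec:pointwise}

From now on $\Omega$ is as in Theorem \ref{Thm:main}. Vectors are identified with complex numbers, so that $\nabla f=2\db f$ for real $f$, and a centered dot denotes the scalar product of $\R^2$. A spinor $(u,iv)$ is an eigenfunction with eigenvalue $\lambda>0$ if and only if
\begin{equation}\label{Eq:system}
2\db u=-\lambda v\quad\text{and}\quad 2\dz v=\lambda u\quad\text{in }\Omega,\qquad v=\nu u\quad\text{on }\partial\Omega.
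\end{equation}
Both components are real analytic in $\Omega$. Set $U:=|u|^2$ and $V:=|v|^2$. Since $2\dz(\bar uv)=\lambda(U-V)$ is real, the field $\bar uv$ is curl free, and on $\partial\Omega$ it equals $U\nu$. As $\Omega$ is simply connected, there is a real function $h$, the \emph{stream function}, with $\nabla h=-2\lambda\bar uv$ in $\Omega$ and $h=0$ on $\partial\Omega$.

Dilations do not change the values of $U$, $V$, and $h$, so we may take $\lambda=1$. Then
\begin{equation}\label{Eq:h}
-\Delta h=2(U-V)\quad\text{and}\quad|\nabla h|^2=4UV\quad\text{in }\Omega,\qquad\partial_\nu h=-2U\quad\text{on }\partial\Omega.
\end{equation}
Set $g:=U-h$ and $\tilde g:=V+h$. Dividing the equations in \eqref{Eq:system} by $u$ and $v$ we find
\begin{equation}\label{Eq:conjugate}
\frac{\nabla g}{U}=-2i\nabla\arg u\quad\text{where }u\neq0,\qquad\frac{\nabla\tilde g}{V}=2i\nabla\arg v\quad\text{where }v\neq0.
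\end{equation}
In particular, both fields are divergence free. We will also use the quadratic forms
\[
\mathcal Q_\lambda(\varphi):=4\int_\Omega|\db\varphi|^2+\lambda\int_{\partial\Omega}|\varphi|^2-\lambda^2\int_\Omega|\varphi|^2,\qquad\varphi\in H^1(\Omega;\C).
\]

\begin{proposition}\label{Prop:pointwise}
Assume that $\lambda_1(\Omega)=1$, and let $(u,v)\neq0$ solve \eqref{Eq:system} with $\lambda=1$. Then $u,v\in W^{1,4}(\Omega)\subset C(\overline\Omega)$, the function $u$ has no zeros in $\overline\Omega$, and
\begin{equation}\label{Eq:pointwise}
h>0\quad\text{and}\quad\frac hU+\frac14\Big(1+\frac VU\Big)^2\leq1\quad\text{in }\Omega.
\end{equation}
In particular, $V\leq U$. Moreover, $\mathcal Q_1(\varphi)>0$ unless $\varphi$ is a multiple of $u$.
\end{proposition}

The proposition follows by a continuity argument from the next lemma, which we prove afterwards.

\begin{lemma}\label{Lemma:conditional}
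Let $u,v\in W^{1,4}(\Omega)$ solve \eqref{Eq:system} with $\lambda=1$, and assume that $u$ has no zeros in $\overline\Omega$. Then \eqref{Eq:pointwise} holds, $\mathcal Q_1(\varphi)>0$ unless $\varphi$ is a multiple of $u$, and the eigenvalue is simple.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{Prop:pointwise}]
Assume that $0\in\Omega$ and let $\Psi:\disk\to\Omega$ be a conformal map with $\Psi(0)=0$. By the Kellogg-Warschawski theorem \cite[Chapter 3]{Pom}, $\Psi'$ has no zeros in $\overline\disk$ and is H\"older continuous of every order less than $1$. The Cauchy estimates then give $\Psi'\in W^{1,4}(\disk)$.

For $\epsilon\in[0,1]$ let $\Psi_\epsilon(z):=\Psi(\epsilon z)/\epsilon$, with $\Psi_0(z):=\Psi'(0)z$, and let $\Omega_\epsilon:=\Psi_\epsilon(\disk)$. The substitution
\[
\hat u:=\sqrt{\Psi_\epsilon'}\;u\circ\Psi_\epsilon,\qquad\hat v:=\overline{\sqrt{\Psi_\epsilon'}}\;v\circ\Psi_\epsilon
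\]
turns \eqref{Eq:system} in $\Omega_\epsilon$ into $\D_\disk(\hat u,i\hat v)=\lambda\rho_\epsilon(\hat u,i\hat v)$, where $\rho_\epsilon:=|\Psi_\epsilon'|$. Thus $1/\lambda_1(\Omega_\epsilon)$ is the largest eigenvalue of $\rho_\epsilon^{1/2}\D_\disk^{-1}\rho_\epsilon^{1/2}$, and it depends continuously on $\epsilon$. The $L^2$-normalized first eigenfunctions $(\hat u,\hat v)$ are bounded in $H^1(\disk)\subset L^4(\disk)$, uniformly in $\epsilon$. By the boundary condition, $z^{-1}\hat v(1/\bar z)$ extends $\hat u$ across $\partial\disk$ without a jump. The interior $L^4$ estimates for $\db$ and $\dz$ now show that these eigenfunctions are bounded in $W^{1,4}(\disk)$. Hence they form a relatively compact subset of $C(\overline\disk;\C^2)$.

Let $I$ be the set of $\epsilon\in[0,1]$ for which $\Omega_\epsilon$ has a first eigenfunction such that $u$ has no zeros in $\overline{\Omega_\epsilon}$. Then $0\in I$, since $u=J_0(R|z|)$ for the unit disk. By Lemma \ref{Lemma:conditional}, $\lambda_1(\Omega_\epsilon)$ is simple for $\epsilon\in I$. Together with the compactness above, this shows that $I$ is open.

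If $\epsilon$ is a limit of points of $I$, then \eqref{Eq:pointwise} and compactness give a first eigenfunction in $\Omega_\epsilon$ with $V\leq U$ and $0\leq h\leq U$. Its stream function is superharmonic. It is not identically zero, since $uv\equiv0$ would force $u=v=0$. Therefore $U\geq h>0$ in $\Omega_\epsilon$, while $U>0$ on $\partial\Omega_\epsilon$ by Hopf's lemma and \eqref{Eq:h}. So $I$ is closed. We conclude that $1\in I$, and Lemma \ref{Lemma:conditional} applies to $\Omega$.
\end{proof}

The proof of the lemma is based on a subharmonic function, in the spirit of the $P$-function method \cite{Sp}.

\begin{proof}[Proof of Lemma \ref{Lemma:conditional}]
At a critical point of $h$ we have $V=0$, and thus $\Delta h<0$. So $h$ has no interior minimum, and $h>0$ in $\Omega$. Since $\dv(\nabla g/U)=0$ and $g=U>0$ on $\partial\Omega$, we also have $g>0$ in $\overline\Omega$. Set
\[
\mathbf m:=\frac vu=-\frac{\nabla h}{2U},\qquad\mathbf a:=\frac{\nabla g}{2U},\qquad T:=\frac VU=|\mathbf m|^2,\qquad G:=\frac Ug\geq1.
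\]
By \eqref{Eq:h} and \eqref{Eq:conjugate}, we have $\dv\mathbf a=0$ and, where $v\neq0$,
\begin{gather*}
\nabla\log U=2(\mathbf a-\mathbf m),\qquad\dv\mathbf m=1+T-2\,\mathbf m\cdot\mathbf a,\\
\nabla\log G=-2\big(\mathbf m+(G-1)\mathbf a\big),\qquad\Delta\log T=2\dv\big((1+T^{-1})\mathbf m\big).
\end{gather*}
It follows that
\begin{align*}
\Delta\log G&=-2\dv\mathbf m+4G\big(\mathbf m+(G-1)\mathbf a\big)\cdot\mathbf a,\\
\Delta\log(1+T)&=2\dv\mathbf m-1+T^{-1}|\nabla\log(1+T)-\mathbf m|^2,
\end{align*}
and therefore
\[
\Delta\log\big((1+T)^2G\big)=\frac2T|\nabla\log(1+T)-\mathbf m|^2+2|\mathbf m+(G-1)\mathbf a|^2+2(G^2-1)|\mathbf a|^2\geq0.
\]
The function $\log((1+T)^2G)$ is smooth in $\Omega$ and $\{v\neq0\}$ is dense, so it is subharmonic in $\Omega$. It equals $\log4$ on $\partial\Omega$. Hence $(1+T)^2G\leq4$, which is \eqref{Eq:pointwise}.

Finally, every $\varphi\in H^1(\Omega;\C)$ can be written as $uf$ with $f\in H^1(\Omega;\C)$. As observed in \cite{AQ},
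\begin{equation}\label{Eq:ground}
\mathcal Q_1(uf)=\int_\Omega\Big((4U-2h)|\db f|^2+2h|\dz f|^2\Big).
\end{equation}
To see this for smooth $f$, subtract from $\mathcal Q_1(uf)$ the real part of the weak form of \eqref{Eq:system} tested against $u|f|^2$. Since $2\bar u\,\db u=\db h$, what remains is $4\int_\Omega U|\db f|^2+2\re\int_\Omega\dz h\,(\bar f\db f-f\db\bar f)$, and an integration by parts gives \eqref{Eq:ground}. The general case follows by density. Thus $\mathcal Q_1(uf)>0$ unless $f$ is constant. As $\mathcal Q_1$ vanishes on the first component of every solution of \eqref{Eq:system} with $\lambda=1$, the eigenvalue is simple.
\end{proof}

\section{Integral relations for the stream function}\label{Sec:relations}

In the rest of the paper $\lambda_1(\Omega)=1$, and $(u,v)$ is as in Proposition \ref{Prop:pointwise}. Let $h_*:=\max h$ and, outside the null set $\{v=0\}$, let
\[
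w:=|u||v|,\qquad\xi:=\log\frac{|u|}{|v|}\geq0,\qquad s:=\sinh\xi.
\]
Then $U-V=2ws$ and $U+V=2w\cosh\xi$. A function $f$ on $[0,h_*]$ is identified with the function $f(h)$ on $\Omega$, and we define
\[
\omega_f:=-\tfrac12\dv(f\nabla h)=f\,(U-V)-2f'\,UV.
\]
By Sard's theorem and the minimum principle, almost every superlevel set $\{h>\ell\}$ with $0<\ell<h_*$ is a union of finitely many smooth Jordan domains. We denote their number by $\chi(\ell)\geq1$. We also write $K(X):=X\log X-X+1$ and $x^\pm:=\max\{\pm x,0\}$.

\begin{proposition}\label{Prop:relations}
Let $f\in C^1([0,h_*])$.
\begin{enumerate}[label=$(\roman*)$]
\item We have $\int_\Omega\omega_f=f(0)\int_{\partial\Omega}U$. This remains true if we only assume that $f\in C^1([0,h_*))$ and $f'(\ell)=O(1/(h_*-\ell))$.
\item We have $\int_\Omega\big(\omega_f\,\xi-f(U+V)\big)=-\pi\int_0^{h_*}f\chi$.
\item If $f(0)=0$, then $\int_\Omega\big(\omega_f\log w+f(U-V)\big)=\pi\int_0^{h_*}f\chi$.
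\item Assume that $f\geq0$, $f(0)=0$, and $h_*<1$. Given a constant $g_0>0$, set $X:=\sqrt{U/(g_0+h)}$. Then
\begin{gather}
\int_\Omega\bigg(2\omega_f\frac{K(X)}X+2fV(X^2-1)\Big(1-\frac1X\Big)\bigg)\leq0,\label{Eq:subU}\\
\int_\Omega\bigg(\omega_f\log^+\frac V{10-h}-2fU\Big(\frac V{10-h}-1\Big)^+\bigg)\leq0.\label{Eq:subV}
\end{gather}
\end{enumerate}
\end{proposition}

\begin{proof}
Note first that $\log V\in L^1(\Omega)$, because $V$ is real analytic in $\Omega$ and positive near $\partial\Omega$. Moreover, $V\leq C|\nabla h|^2\leq C'(h_*-h)$, because $h$ is smooth near the set where it attains its maximum.

The first claim in $(i)$ is the divergence theorem. For the second one, apply it to $f(\min\{h,h_*-\epsilon\})$ and let $\epsilon\downarrow0$, using the two facts above and dominated convergence.

Next, $f\nabla h$ is the gradient of a function that vanishes on $\partial\Omega$, so it is orthogonal to the divergence free field $\nabla g/U$. Since $\nabla\log U=\nabla g/U+\nabla h/U$, an integration by parts gives
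\begin{equation}\label{Eq:logU}
\int_\Omega\omega_f\log U=f(0)\int_{\partial\Omega}U\log U+2\int_\Omega fV.
\end{equation}
We do the same with $\log(V+\epsilon)$ and let $\epsilon\downarrow0$, which is allowed because $|\nabla h||\nabla V|/V\leq4|u||\nabla v|$. Let $\mathbf e:=-\nabla h/|\nabla h|$ be the outward normal of the superlevel sets. By \eqref{Eq:conjugate},
\[
\nabla h\cdot\nabla\log V=-4U+2|\nabla h|\,(i\mathbf e)\cdot\nabla\arg v.
\]
We have $v=e^{-\xi}\mathbf e\,u$, and $u$ has no zeros. Hence $\arg v$ increases by $2\pi$ along each regular level curve, and the coarea formula yields
\begin{equation}\label{Eq:logV}
\int_\Omega\omega_f\log V=f(0)\int_{\partial\Omega}U\log U-2\int_\Omega fU+2\pi\int_0^{h_*}f\chi.
\end{equation}
Half the difference of \eqref{Eq:logU} and \eqref{Eq:logV} is $(ii)$, and half their sum gives $(iii)$.

To prove \eqref{Eq:subU}, regard $X=\sqrt{(g+h)/(g_0+h)}$ and $\mathcal K:=2f(h)K(X)/X$ as functions of the two variables $h$ and $g$. The integrand in \eqref{Eq:subU} is then $\mathcal K(U-V)-2(\partial_h\mathcal K)UV$. Since $\int_\Omega\dv(\mathcal K\nabla h)=0$, the integral equals
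\[
\frac12\int_\Omega\partial_g\mathcal K\,\nabla g\cdot\nabla h=\frac12\int_\Omega\partial_h\mathcal C\,\frac{\nabla h\cdot\nabla g}U,\qquad\text{where}\quad\mathcal C(h,g):=\int_0^hf(\ell)\bigg(1-\sqrt{\frac{g_0+\ell}{g+\ell}}\bigg)d\ell.
\]
The function $\mathcal C(h,g)$ vanishes on $\partial\Omega$, so we may use it to test $\dv(\nabla g/U)=0$. This shows that the last expression equals $-\frac12\int_\Omega\partial_g\mathcal C\,|\nabla g|^2/U$, which is nonpositive because $\partial_g\mathcal C\geq0$.

In the same way, with $\mathcal K(h,\tilde g):=f(h)\log^+\frac{\tilde g-h}{10-h}$, the integral in \eqref{Eq:subV} equals $\frac12\int_{\{\tilde g>10\}}f\,\nabla h\cdot\nabla\tilde g/V$. To see that this is nonpositive, test $\dv(\nabla\tilde g/V)=0$ with $\min\{1,(\tilde g-10)^+/\epsilon\}\int_0^hf$, which is supported in $\{V\geq9\}$, and let $\epsilon\downarrow0$.
\end{proof}

\section{Trial functions for the \texorpdfstring{$\overline\partial$}{d-bar}-Robin Laplacian}\label{Sec:trial}

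For $\lambda>0$, the $\overline\partial$-Robin Laplacian $\mathcal R_\lambda$ acts as $-\Delta$ on the functions $\varphi\in H^1(\Omega;\C)$ such that $\db\varphi\in H^1(\Omega;\C)$ and $2\bar\nu\db\varphi+\lambda\varphi=0$ on $\partial\Omega$. We need the following facts from \cite[Theorems 1.1--1.3]{Du}. The operator $\mathcal R_\lambda$ is self-adjoint with compact resolvent. Its quadratic form is $4\int_\Omega|\db\varphi|^2+\lambda\int_{\partial\Omega}|\varphi|^2$, on a domain that contains $H^1(\Omega;\C)$. Its eigenvalues $\mu_1(\lambda)\leq\mu_2(\lambda)\leq\dots$ are continuous functions of $\lambda$.

For $k>0$ we denote the Legendre transform of $k\cosh$ by
\[
\Theta_k(x):=\sup_{\eta\in\R}\,(x\eta-k\cosh\eta)=x\arsinh(x/k)-\sqrt{k^2+x^2}.
\]
The next criterion bounds $\lambda_2(\Omega)$ in terms of the first eigenfunction alone.

\begin{proposition}\label{Prop:criterion}
Let $b\in C^1([0,h_*])$ be nonincreasing, with $b(0)=1$, $b(h_*)=0$, and $b'(h_*)<0$. Set $y:=-wb'/b$ and
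\[
\mathcal T:=\int_\Omega2bw\Big((s+y)\xi-\cosh\xi-\Theta_\kappa(s+y)\Big)-2\pi\int_0^{h_*}b.
\]
If $\mathcal T\geq0$, then $\lambda_2(\Omega)\leq\kappa$. If $\mathcal T>0$, then $\lambda_2(\Omega)<\kappa$.
\end{proposition}

\begin{proof}
Define $\eta$ by $\kappa\sinh\eta=s+y$. By Proposition \ref{Prop:pointwise} we have $\eta\geq0$, and so
\[
\omega_b=2bw(s+y)=\kappa\,bw\,e^\eta(1-e^{-2\eta})\geq0.
\]
Recall that $\mathbf e=-\nabla h/|\nabla h|$. Let $\phi\in W^{1,4}(\Omega;\C)$ solve
\[
2\db\phi=(e^{-\xi}-\kappa e^{-\eta})\,\mathbf e\quad\text{in }\Omega,\qquad\re\phi=0\quad\text{on }\partial\Omega.
\]
The right-hand side is bounded, and $\phi$ is obtained by adding a holomorphic function to its Cauchy transform. Let $\Phi$ be either a conformal map from $\Omega$ onto $\disk$ or the constant $1$, and set
\[
\varphi:=u\,e^\phi\,\Phi\in H^1(\Omega;\C).
\]
Since $2\db u=-e^{-\xi}\mathbf e\,u$, we have $2\db\varphi=-\kappa e^{-\eta}\mathbf e\,\varphi$. Also, $|\varphi|^2=U$ on $\partial\Omega$. Using Proposition \ref{Prop:relations} $(i)$ and $x-1\geq\log x$, we get
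\begin{align*}
-\frac1\kappa\mathcal Q_\kappa(\varphi)&=\kappa\int_\Omega(1-e^{-2\eta})|\varphi|^2-\int_{\partial\Omega}U=\int_\Omega\omega_b\Big(\frac{|\varphi|^2}{bw\,e^\eta}-1\Big)\\
&\geq\int_\Omega\omega_b\big(\xi-\eta-\log b+2\re\phi+2\log|\Phi|\big).
\end{align*}

We compute the last three terms. Proposition \ref{Prop:relations} $(i)$ with $f=b\log b$ gives $-\int_\Omega\omega_b\log b=\int_\Omega2bwy$. Next, $2\omega_b=-\Delta B$, where $B:=\int_0^hb$ vanishes on $\partial\Omega$. Since $2\db\phi-\nabla\re\phi$ is divergence free,
\[
\int_\Omega2\omega_b\re\phi=\int_\Omega b\,\nabla h\cdot2\db\phi=\int_\Omega2bw\,(\kappa e^{-\eta}-e^{-\xi}).
\]
If $\Phi$ is conformal, $\log|\Phi|$ is a multiple of the Green function of $\Omega$, and
\[
\int_\Omega2\omega_b\log|\Phi|=-2\pi B(\Phi^{-1}(0))\geq-2\pi\int_0^{h_*}b.
\]
This lower bound is trivial for $\Phi=1$. As $y+\kappa e^{-\eta}-e^{-\xi}=\kappa\cosh\eta-\cosh\xi$, we conclude that
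\begin{equation}\label{Eq:QT}
\mathcal Q_\kappa(\varphi)\leq-\kappa\mathcal T\quad\text{for every choice of }\Phi.
\end{equation}

We now choose $\Phi$ by Szeg\H{o}'s topological argument \cite{Sz}. Let $\varphi_1$ be a first eigenfunction of $\mathcal R_\kappa$ and let $I_0:=\int_\Omega ue^\phi\,\overline{\varphi_1}$. If $I_0=0$, take $\Phi=1$. Otherwise, fix a conformal map $\Phi_0:\Omega\to\disk$. The function
\[
\zeta\mapsto\int_\Omega ue^\phi\,\frac{\Phi_0-\zeta}{1-\bar\zeta\Phi_0}\,\overline{\varphi_1}
\]
is continuous in $\overline\disk$ and equals $-I_0\zeta$ on $\partial\disk$, so it has a zero in $\disk$. In both cases we obtain a trial function $\varphi\perp\varphi_1$. By \eqref{Eq:QT}, $\mu_2(\kappa)\leq\kappa^2$ if $\mathcal T\geq0$, and the inequality is strict if $\mathcal T>0$.

On the other hand, $\mu_2(1)>1$ by the last claim of Proposition \ref{Prop:pointwise}. Hence $\mu_2(\lambda)=\lambda^2$ for some $\lambda\in(1,\kappa]$, with $\lambda<\kappa$ if $\mathcal T>0$. If $\varphi_2$ is a corresponding eigenfunction of $\mathcal R_\lambda$, then $(\varphi_2,-2\db\varphi_2/\lambda)$ solves \eqref{Eq:system}. Thus $\lambda$ is an eigenvalue of $\D_\Omega$ larger than $\lambda_1(\Omega)$, and $\lambda_2(\Omega)\leq\lambda$.
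\end{proof}

\section{Proof of Theorem \ref{Thm:main}}\label{Sec:proof}

The function $b$ and the multipliers to be used in Proposition \ref{Prop:relations} come from the disk of radius $R$, whose first two eigenvalues are $1$ and $\kappa$. For $0<r\leq R$ we set
\begin{gather*}
t:=\frac{J_1(r)}{J_0(r)},\qquad w_0:=J_0(r)J_1(r),\qquad\xi_0:=-\log t,\qquad\xi_1:=\log\frac{J_1(\kappa r)}{J_2(\kappa r)},\\
s_0:=\sinh\xi_0,\qquad c_0:=\cosh\xi_0,\qquad s_1:=\kappa\sinh\xi_1,\qquad c_1:=\kappa\cosh\xi_1,\\
y_0:=s_1-s_0,\qquad\delta:=\kappa e^{-\xi_1}-t=c_1-c_0-y_0.
\end{gather*}
Note that $\xi_0(R)=\xi_1(R)=0$. Let $b$ be the multiple of $J_1(\kappa r)J_2(\kappa r)/w_0$ that equals $1$ at $r=R$, and define
\[
p:=\frac{2S-3}{2R-1}=1.20881\ldots,\qquad n:=p(2rc_0-1)-b(2rc_1-3),\qquad q:=1-b,\qquad a:=\frac{n-q}2.
\]
The functions $n$, $q$, and $a$ vanish at $r=R$. Denoting $d/dr$ by a dot, the recurrence relations for Bessel functions give
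\begin{equation}\label{Eq:ODE}
\begin{gathered}
\dot\xi_0=\frac1r-2c_0,\qquad\dot\xi_1=\frac3r-2c_1,\qquad\frac{\dot w_0}{w_0}=2s_0-\frac1r,\\
\dot b=2by_0,\qquad\dot n+2ns_0=2(pc_0-bc_1).
\end{gathered}
\end{equation}
The coefficients that will appear in the final integrand are
\begin{gather*}
A:=\frac at,\qquad Q:=qt,\qquad M:=(q+a)t,\qquad N:=\frac nt=\frac qt+2A,\\
L:=(p-1)c_0+\frac{b\,\delta c_0}{c_0+\delta},\qquad\beta:=-2\dot a,\qquad\gamma:=\max\{-\beta,Q/3\}.
\end{gather*}

We need two lemmas that do not involve $\Omega$. Their proofs close the section.

\begin{lemma}\label{Lemma:Bessel}
The functions $b$, $n$, and $a$ are smooth functions of $r^2\in[0,R^2]$, and $b/r^2$ has a positive limit as $r\downarrow0$. For $0<r<R$, the quantities $y_0$, $\delta$, $q$, and $a$ are positive, $rc_0\leq R$, and
\begin{equation}\label{Eq:coefficients}
\begin{gathered}
Q\leq\tfrac35L,\qquad2A+\beta^+\leq\tfrac{14}5L,\qquad\gamma\leq\tfrac32Q,\qquad3Q+6\gamma\leq N,\\
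2A-2M+\beta\geq-\tfrac13Q,\qquad M\leq2A.
\end{gathered}
\end{equation}
\end{lemma}

\begin{lemma}\label{Lemma:elementary}
Let $0<r<R$ and $5\leq Y_1\leq\sqrt{40}/t$. Let $X\geq tY>0$, and assume that $X^2\geq3/4$ if $X\leq Y$. Set
\begin{gather*}
P:=Y(X-1),\qquad Z:=X(Y-1),\qquad W:=X-Y=P-Z,\\
k(Y):=\frac{Y\big(Y\log\min\{Y,Y_1\}-Y+1\big)}{(Y-1)^2},\qquad\Xi:=\Big(\frac{2A}Y-\frac{2M}X+\beta\Big)PZ+2MYK(Y),
\end{gather*}
with $k(1):=1/2$. Then
\begin{align*}
\Sigma:={}&\frac{q+a}tX^2(Y^2-1-2\log Y)+\big(A+\beta k(Y)\big)Z^2-2AX^2\Big(\frac{Y^2}{Y_1^2}-1\Big)^+\\
&+\Xi-QP^2+L\min\Big\{1,\frac XY\Big\}W^2
\end{align*}
is nonnegative, and it vanishes only if $X=Y=1$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
By scaling, $\lambda_1(\Omega)=1$. Let $g_0:=J_0(R)^2=0.3002\ldots$ and normalize the eigenfunction so that $h_*=1-g_0$. Through the relation
\[
h=J_0(r)^2-g_0,\qquad\frac{dh}{dr}=-2w_0,
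\]
every function of $r\in[0,R]$ becomes a function of $h\in[0,h_*]$, and hence a function on $\Omega$. By Lemma \ref{Lemma:Bessel}, $b$ is admissible in Proposition \ref{Prop:criterion}. It is therefore enough to show that $\mathcal T\geq0$, with equality only for disks.

We compare the eigenfunction with that of the disk by means of
\[
X:=\frac{|u|}{J_0(r)},\qquad Y:=\frac{|v|}{J_1(r)},\qquad E:=XY=\frac w{w_0}.
\]
In these variables,
\begin{equation}\label{Eq:dictionary}
e^{\xi-\xi_0}=\frac XY,\qquad2Es=\frac{X^2}t-tY^2,\qquad y=y_0E,\qquad\omega_f=2w\Big(fs+\frac12\dot fE\Big).
\end{equation}

\emph{Step 1: adding the identities.} Let $f_0:=n-p\xi_0+b\xi_1+n\log w_0$. This function vanishes at $r=R$ and has a logarithmic singularity at $r=0$, so $\int_\Omega\omega_{f_0}=0$ by Proposition \ref{Prop:relations} $(i)$. We add this identity to $\mathcal T$, add $(ii)$ with $f=p-b$, and subtract $(iii)$ with $f=n$. The result is
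\begin{equation}\label{Eq:Tpsi}
\mathcal T=\int_\Omega2w\psi+\pi\int_0^{h_*}\big((p-b+n)\chi-2b\big),
\end{equation}
where
\[
\psi:=p\,\Theta_1(s)-b\,\Theta_\kappa(s+y_0E)-\Big(ns+\frac12\dot nE\Big)\log w+(f_0-n)s+\frac12\dot f_0E.
\]
Since $\chi\geq1$ and $p-b+n>0$, the last integral in \eqref{Eq:Tpsi} is at least
\[
\int_0^{h_*}(p+n-3b)=\int_0^R4rw_0(pc_0-bc_1)\,dr=2\big[rw_0n\big]_0^R=0,
\]
where we used \eqref{Eq:ODE}. Hence $\mathcal T\geq\int_\Omega2w\psi$.

By \eqref{Eq:ODE} again, $\frac12\dot f_0=\frac12\dot n\log w_0+by_0\xi_1+pc_0-bc_1$, and $pc_0-bc_1=\frac12\dot n+ns_0$. Therefore
\begin{equation}\label{Eq:psi}
\psi=pD_0(s)-bD_1(s+y_0E)-\tfrac12\dot nK(E)+n\big(s_0(E-1)-s\log E\big),
\end{equation}
with $D_0(x):=\Theta_1(x)-\xi_0x+c_0$ and $D_1(x):=\Theta_\kappa(x)-\xi_1x+c_1$.

\emph{Step 2: estimating $D_1$.} Since $s_1=s_0+y_0$ and $c_1=c_0+\delta+y_0$, we have
\begin{align*}
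D_1(s+y_0E)&=\sup_\epsilon\Big(s\epsilon-(c_0+\delta)(\cosh\epsilon-1)-s_0\sinh\epsilon+y_0(E\epsilon-e^\epsilon+1)\Big)\\
&\leq\widetilde D(s)+y_0K(E),
\end{align*}
where $\widetilde D(s)$ is the supremum of the first three terms. This function and its derivative vanish at $s_0$, and $\widetilde D''(s)=(\tilde\kappa^2+s^2)^{-1/2}$ with $\tilde\kappa^2:=(c_0+\delta)^2-s_0^2>1$.

Write $pD_0-b\widetilde D=qD_0+H$, with $H:=(p-1)D_0+b(D_0-\widetilde D)$. Then $H(s_0)=H'(s_0)=0$ and
\[
H''(s)=\frac{p-1}{\sqrt{1+s^2}}+b\bigg(\frac1{\sqrt{1+s^2}}-\frac1{\sqrt{\tilde\kappa^2+s^2}}\bigg),\qquad H''(s_0)=\frac L{c_0^2}.
\]
For $s\geq0$, the function $H''$ decreases and $(1+s^2)^{3/2}H''$ increases. The second derivative of $\cosh(\xi-\xi_0)$ with respect to $s$ is $c_0(1+s^2)^{-3/2}$. So for $s\geq s_0$ we get $H\geq L(\cosh(\xi-\xi_0)-1)$. For $0\leq s\leq s_0$ we get $H\geq L(s_0-s)^2/(2c_0^2)$, and in this case $s_0-s=\frac12(1-X/Y)(1/t+tY/X)\geq c_0(1-X/Y)$. In both cases,
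\[
2EH\geq L\min\{1,X/Y\}(X-Y)^2.
\]
We insert these bounds in \eqref{Eq:psi}. Using $\beta=-\dot n-2by_0$, the formula $D_0(s)=s(\xi-\xi_0)-\cosh\xi+c_0$, and \eqref{Eq:dictionary}, we obtain
\begin{equation}\label{Eq:psi2}
\begin{split}
\frac{2w\psi}{w_0}\geq{}&q\bigg(\Big(\frac{X^2}t-tY^2\Big)\log\frac XY-\frac{X^2}t-tY^2+\Big(\frac1t+t\Big)XY\bigg)\\
&+(q+2a)\bigg(\Big(\frac1t-t\Big)XY(XY-1)-\Big(\frac{X^2}t-tY^2\Big)\log(XY)\bigg)\\
&+\beta XYK(XY)+L\min\Big\{1,\frac XY\Big\}(X-Y)^2.
\end{split}
\end{equation}

\emph{Step 3: adding the inequalities.} We use Proposition \ref{Prop:relations} $(iv)$ with $f=a$. By \eqref{Eq:dictionary}, $\omega_a/w_0=a(X^2/t-tY^2)-\frac12\beta X^2Y^2$. Hence the integrand of \eqref{Eq:subU}, divided by $w_0$, equals
\begin{equation}\label{Eq:addU}
2AXK(X)+2atY^2(X^2-X-\log X)-\beta XY^2K(X).
\end{equation}
Let $Y_1:=\sqrt{10-h}/J_1(r)$. Since $V\leq U$, the integrand of \eqref{Eq:subV}, divided by $w_0$, is at least
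\begin{equation}\label{Eq:addV}
-\beta X^2Y^2\log^+\frac Y{Y_1}-2AX^2\Big(\frac{Y^2}{Y_1^2}-1\Big)^+.
\end{equation}
When we add \eqref{Eq:addU} to the right-hand side of \eqref{Eq:psi2}, all the terms containing $\log X$ cancel. Apart from the term with $L$, and in the notation of Lemma \ref{Lemma:elementary}, the sum is
\begin{align*}
&\frac{q+a}tX^2(Y^2-1-2\log Y)+A\big(Z^2+2Z(X-1)\big)\\
&\qquad+2M\big(YK(Y)-(Y-1)P\big)-QP^2+\beta\big(X^2YK(Y)+PZ\big).
\end{align*}
Adding also \eqref{Eq:addV} we obtain exactly $\Sigma$. Consequently,
\begin{equation}\label{Eq:final}
\mathcal T\geq\int_\Omega w_0\,\Sigma.
\end{equation}

\emph{Step 4: conclusion.} We check the hypotheses of Lemma \ref{Lemma:elementary} at the points of $\Omega$ where $v\neq0$. The bounds on $Y_1$ follow from $J_1(r)^2\leq g_0\leq J_0(r)^2$. The condition $X\geq tY$ is $V\leq U$. Next, since $rc_0\leq R<3/2$,
\[
\frac d{dr}\log(1+t^2)^2=4t\Big(1-\frac1{2rc_0}\Big)\leq\frac83t=-\frac43\,\frac d{dr}\log J_0^2.
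\]
Integrating from $r$ to $R$ we find $g_0/J_0^2\leq\vartheta^{3/4}$, where $\vartheta:=(1+t^2)^2/4$. Thus $h/J_0^2\geq1-\vartheta^{3/4}\geq\frac34(1-\vartheta)$. If $X\leq Y$, then $V/U\geq t^2$, and \eqref{Eq:pointwise} gives $h/U\leq1-\vartheta$. So $X^2=U/J_0^2\geq3/4$ in this case.

By \eqref{Eq:final} and Lemma \ref{Lemma:elementary} we have $\mathcal T\geq0$, and \eqref{Eq:main} follows from Proposition \ref{Prop:criterion}.

Disks give equality in \eqref{Eq:main} by scaling. Conversely, if equality holds, then $\mathcal T=0$, and so $X=Y=1$ almost everywhere. By \eqref{Eq:h} and \eqref{Eq:ODE}, the function $r$ then satisfies $|\nabla r|=1$ and $\Delta r=1/r$ in $\{0<h<h_*\}$. Hence the level curves of $h$ have constant curvature, and the components of the superlevel sets are disks. The components that contain a fixed maximum point of $h$ form a nested family whose union is $\Omega$. Therefore $\Omega$ is a disk.
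\end{proof}

We turn to the two lemmas, beginning with the one that only uses \eqref{Eq:coefficients}.

\begin{proof}[Proof of Lemma \ref{Lemma:elementary}]
We first bound the first line in the definition of $\Sigma$. For $Y\leq Y_1$ we have $k(Y)=\int_0^1\frac{(1-\theta)Y}{1+\theta(Y-1)}\,d\theta$, which is increasing, and $k(Y_1)\leq\log Y_1$. For $Y\geq Y_1$, the function $k$ decreases to $\log Y_1-1>1/2$. Thus
\[
0\leq k\leq\frac12\quad\text{if }Y\leq1,\qquad\frac12\leq k\leq\log Y_1\leq\frac52+\frac1{20t^2}\quad\text{if }Y\geq1.
\]

If $Y\leq1$, then $Y^2-1-2\log Y\geq2(Y-1)^2$. So the first line is at least $\Gamma_1Z^2$, where
\[
\Gamma_1:=\tfrac32N-\tfrac12\gamma\geq\tfrac{17}{12}N\geq\max\{7Q,2A\}.
\]
If $Y\geq1$, we use $Y^2-1-2\log Y\geq(Y-1)^2$ and $(Y^2/25-1)^+\leq(Y-1)^2/24$. We also have $\frac1{12}A+\frac\gamma{20t^2}\leq\frac3{40}(2A+q/t)=\frac3{40}N$. So the first line is at least $(\Gamma_2+\frac12\beta^+)Z^2$, where
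\[
\Gamma_2:=\tfrac{37}{40}N-\tfrac52\gamma\geq\max\{2.77\,Q+3.05\,\gamma,\,A\}.
\]
There are six cases. In each of them the resulting lower bound is positive unless $X=Y=1$.

\emph{Case $Y\leq1\leq X$.} Here $W=P+|Z|\geq X-1$, and so $\Xi\geq-2A|Z|W-\beta^+P|Z|$. Therefore
\[
\Sigma\geq(\Gamma_1-2A)Z^2-(2A+\beta^+)P|Z|-QP^2+LW^2\geq L\big(Z^2-\tfrac45P|Z|+\tfrac25P^2\big).
\]

\emph{Case $X\leq1\leq Y$.} Let $\epsilon:=1-X$. Since $X\geq0.866$, we have $|P|=\epsilon+\epsilon Z/X\leq\epsilon+Z/6$. Since $M\geq Q$, we have $2M(Y-1)|P|-QP^2\geq-Q\epsilon^2$. From $1/Y\geq2-Y$ we get $(X/Y)W^2\geq X\epsilon^2+(1+X)\epsilon Z$. Setting $\theta:=(2A+\beta^+)/L\in(0,2.8]$, we deduce that
\[
\Sigma\geq L\big(\tfrac13\theta Z^2-(\theta-1.866)^+\epsilon Z+0.266\,\epsilon^2\big).
\]
This quadratic form is positive definite for every such $\theta$.

\emph{Case $Y\leq X\leq1$.} Here $|P|\leq|Z|$ and $2YK(Y)\geq Y(1-Y)^2\geq PZ/X\geq0$. As $M\leq2A$, we get $\Xi\geq-\gamma Z^2$. Hence $\Sigma\geq(\Gamma_1-\gamma-Q)Z^2$.

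\emph{Case $X\leq Y\leq1$.} Here $|P|=|Z|+|W|$, $2YK(Y)\geq Z^2$, and $2/X\leq2.31$. Therefore
\[
\Xi\geq MZ^2-\big(0.31M+\tfrac13Q\big)PZ\geq-0.035\,MW^2-\tfrac13QPZ.
\]
Since $M\leq2.8L$, we have $0.866L-0.035M\geq0.768L\geq1.28\,Q$. Hence
\[
\Sigma\geq Q\big(\tfrac{17}3Z^2-\tfrac73|ZW|+0.28\,W^2\big).
\]

\emph{Case $1\leq X\leq Y$.} Here $0\leq P\leq Z$ and $2YK(Y)\geq(Y-1)^2$. We have $M=Q+at$, and $A/Y\geq at/X$ because $X\geq tY$. Thus $\Xi\geq Q\big((Y-1)^2-2(Y-1)P\big)-\gamma Z^2\geq-QP^2-\gamma Z^2$. Hence $\Sigma\geq(\Gamma_2-2Q-\gamma)Z^2$.

\emph{Case $1\leq Y\leq X$.} Here $Z,W\geq0$. The coefficient of $PZ$ in $\Xi$ is at least $\beta+2(A-M)/Y\geq\min\{\beta,\,\beta+2A-2M\}\geq-\gamma$. Hence
\[
\Sigma\geq(1.77\,Q+2.05\,\gamma)Z^2-(2Q+\gamma)ZW+\tfrac23QW^2,
\]
and this form is positive definite because $\gamma\leq\frac32Q$.
\end{proof}

Finally, we prove the estimates on Bessel functions. Besides the values of $R$, $S$, and the first zeros of $J_0$, $J_1$, and $J_2$, they only require three Taylor coefficients.

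\begin{proof}[Proof of Lemma \ref{Lemma:Bessel}]
Let $\varrho:=r^2/R^2$ and $\sigma:=1-\varrho$. Define
\[
F_l:=\frac r2\,\frac{J_{l+1}(r)}{J_l(r)},\qquad G_l:=\frac{\kappa r}2\,\frac{J_{l+1}(\kappa r)}{J_l(\kappa r)}.
\]
The recurrence relations give
\begin{gather*}
rt=2F_0,\qquad r\delta=2(G_1-F_0),\qquad rc_0=1+F_0-F_1,\qquad rc_1=2+G_1-G_2,\\
ry_0=1-\varrho\,\mathcal F,\qquad\text{where }\mathcal F:=(G_1+G_2-F_0-F_1)/\varrho.
\end{gather*}
By the partial fraction expansion of $J_{l+1}/J_l$, the coefficient of $\varrho^j$ is $\sum_k(R/j_{l,k})^{2j}$ in $F_l$ and $\sum_k(S/j_{l,k})^{2j}$ in $G_l$. For $j=1,2,3$, the Rayleigh sums $\sum_kj_{l,k}^{-2j}$ equal
\[
\frac1{4(l+1)},\qquad\frac1{16(l+1)^2(l+2)},\qquad\frac1{32(l+1)^3(l+2)(l+3)};
\]
see \cite[Chapter XV]{Wa}. The ratio of the $(j+1)$-th coefficient to the $j$-th one increases with $j$, by the Cauchy-Schwarz inequality. It is bounded by $(R/j_{l,1})^2$ for $F_l$ and by $(S/j_{l,1})^2$ for $G_l$. This gives the following table, in which the coefficients are rounded.
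\[
\begin{array}{c|ccc|c}
&\varrho&\varrho^2&\varrho^3&\text{ratios for }j\geq2\\\hline
F_0&0.51459&0.13240&0.04542&[0.34,\,0.36]\\
F_1&0.25729&0.02207&0.00284&[0.12,\,0.15]\\
G_1&0.86453&0.24914&0.10769&[0.43,\,0.48]\\
G_2&0.57635&0.08305&0.01915&[0.23,\,0.27]
\end{array}
\]
All four series converge beyond $\varrho=1$, which gives the regularity claims. The table determines the signs of all the coefficients used below, because those of $G_1$ have the slowest decay and those of $F_1$ the fastest. For instance, $F_0-F_1$, $G_1-G_2$, and $\mathcal F$ have positive coefficients. Since $rc_0=R$ and $\mathcal F=1$ at $\varrho=1$, we get $rc_0\leq R$ and $y_0>0$.

\emph{Step 1: bounds for $\delta$ and $t$.} We use the following fact: a power series that vanishes at $\varrho=1$, and whose coefficients are first negative and then positive, is negative in $(0,1)$. It applies to $G_1-\kappa F_0$ and to $\varrho(1+F_0-F_1)-2F_0$. On the other hand, $G_1-\frac53F_0$ and $1.03\,\varrho(1+F_0-F_1)-2F_0$ have positive coefficients. Since $\kappa<11/6$, we conclude that
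\begin{equation}\label{Eq:x}
x:=\frac t{c_0}\in(0,1)\quad\text{and}\quad\hat\delta:=\frac\delta{c_0}\qquad\text{satisfy}\qquad0.97x\leq\varrho\leq x,\quad\frac23x\leq\hat\delta\leq\frac56x.
\end{equation}

\emph{Step 2: bounds for $q$.} By \eqref{Eq:ODE}, we have $\log(b/\varrho)=\int_\varrho^1\mathcal F$, and the derivative of $\mathcal F$ at $\varrho=1$ is $\frac12\big(S(2S-3)-R(2R-1)\big)-1<\frac23$. Moreover, $\mathcal F=0.6690\ldots+0.1777\ldots\varrho+\cdots$. Since the coefficients are positive and add up to $1$,
\[
\frac1{1+\sigma}\leq\max\Big\{\frac23,\,1-\frac23\sigma\Big\}\leq\mathcal F\leq1-0.48\sigma+0.16\sigma^2\leq\frac{1+0.6\sigma}{1+\sigma+0.3\sigma^2}.
\]
Integrating, $1+\sigma\leq b/\varrho\leq1+\sigma+0.3\sigma^2$. Equivalently,
\begin{equation}\label{Eq:q}
\sigma^2(1-0.3\varrho)\leq q\leq\sigma^2.
\end{equation}

\emph{Step 3: bounds for $a$.} Let $d:=(p-1)/2=0.10440\ldots$ By the definition of $a$,
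\[
a=\sigma\mathcal E+q(G_1-G_2),\qquad\text{where}\quad\sigma\mathcal E:=d+p(F_0-F_1)-(G_1-G_2).
\]
The series $\sigma\mathcal E$ vanishes at $\varrho=1$, and its coefficients of order at least $2$ are negative. So $\mathcal E$ has positive coefficients. The first four, rounded, are $0.10441$, $0.12725$, $0.09453$, and $0.05746$. At $\varrho=1$ we have $G_1-G_2=S-2$ and, by \eqref{Eq:ODE}, $\mathcal E=-\frac R2\dot a=\frac R2(\kappa-p)\approx0.44780$. Together with \eqref{Eq:q}, this gives
\begin{align*}
a/\sigma&\geq d+0.127\varrho+0.094\varrho^2+0.057\varrho^3+\sigma(0.288\varrho+0.079\varrho^2)\geq d+0.415\varrho-0.137\varrho^2,\\
a/\sigma&\leq0.1045+0.1273\varrho+0.2162\varrho^2+\sigma(0.2882\varrho+0.3418\varrho^2)\leq0.105+0.47\varrho.
\end{align*}
By \eqref{Eq:x}, the bounds obtained so far imply
\begin{equation}\label{Eq:envelopes}
\begin{gathered}
1-x\leq\sigma\leq1-0.97x,\qquad(1-x)(1-1.3x)\leq q\leq\sigma^2,\qquad b\geq0.97x,\\
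\sigma(d+0.4x-0.13x^2)\leq a\leq\sigma(0.105+0.47x),\qquad n\geq(1-x)(1.2-0.5x).
\end{gathered}
\end{equation}

\emph{Step 4: proof of \eqref{Eq:coefficients}.} The inequalities are homogeneous, so we divide all the coefficients by $c_0$ and keep their names. We have $t=xc_0$, $1/t=(2-x)c_0$, and $s_0=(1-x)c_0$. Using \eqref{Eq:ODE} to compute $\beta$, we find
\begin{gather*}
A=a(2-x),\qquad Q=qx,\qquad M=(q+a)x,\qquad N=n(2-x),\\
L=2d+\frac{b\hat\delta}{1+\hat\delta}\geq0.208+0.4\,bx,\qquad\frac\beta2=2a(1-x)-2d+b\hat\delta-qx.
\end{gather*}
From \eqref{Eq:x} and \eqref{Eq:envelopes} we get $b\hat\delta-\frac75b\hat\delta/(1+\hat\delta)\leq0.2x$ and
\begin{align*}
\beta&\geq4(1-x)^2(d+0.4x-0.13x^2)-4d+2x\big(\tfrac23-\tfrac53(1-0.97x)^2\big)\\
&\geq x(-1.236+3.164x-0.498x^2-0.52x^3)\geq-x(1.24-3.14x+x^2).
\end{align*}
Substituting these bounds and \eqref{Eq:envelopes}, and using $0\leq x\leq1$, we obtain
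\begin{align*}
\tfrac35L-Q&\geq0.1248-x+2.4x^2-1.17x^3,\\
\tfrac75L-A&\geq0.081-0.632x+1.36x^2,\\
\tfrac75L-A-\tfrac12\beta&\geq0.079-0.358x+0.56x^2,\\
\tfrac32Q+\beta&\geq x\,(0.26-0.31x+0.95x^2),\\
N-3Q+6\beta&\geq2.4-15.04x+27.36x^2-9.33x^3,\\
2A-2M+\beta+\tfrac13Q=4a(1-x)+\beta-\tfrac53qx&\geq0.416-2.14x+3.06x^2-0.45x^4,\\
2A-M=a(4-3x)-qx&\geq\sigma\,(0.416-0.232x+0.16x^2).
\end{align*}
In addition, $N-5Q=2a(2-x)-2q(3x-1)$ is positive for $x\leq1/3$, and it is at least $2\sigma(1.208-3.534x+2.64x^2)$ for $x\geq1/3$.

All the quadratic polynomials in these eight bounds have negative discriminant. The three polynomials of higher degree are positive at $0$ and $1$, and each has a single critical point in $(0,1)$. In the order in which they appear, these points are near $0.256$, $0.331$, and $0.364$, and the values there exceed $0.006$, $0.07$, and $0.03$. Hence all the right-hand sides are positive, which proves \eqref{Eq:coefficients}.
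\end{proof}

\begin{thebibliography}{99}

\bibitem{AQ} H. Ammari and J. Qiu, \emph{On the Dirac Faber-Krahn conjecture}, arXiv:2610.08665 (2026).

\bibitem{ABLO} P. R. S. Antunes, R. D. Benguria, V. Lotoreichik, and T. Ourmi\`eres-Bonafos, \emph{A variational formulation for Dirac operators in bounded domains. Applications to spectral geometric inequalities}, Comm. Math. Phys. 386 (2021), 781--818.

\bibitem{ABK} P. R. S. Antunes, F. Bento, and D. Krej\v{c}i\v{r}\'ik, \emph{Numerical optimisation of Dirac eigenvalues}, arXiv:2403.18556 (2024).

\bibitem{AB} M. S. Ashbaugh and R. D. Benguria, \emph{A sharp bound for the ratio of the first two eigenvalues of Dirichlet Laplacians and extensions}, Ann. of Math. 135 (1992), 601--628.

\bibitem{BFSV1} R. D. Benguria, S. Fournais, E. Stockmeyer, and H. Van Den Bosch, \emph{Self-adjointness of two-dimensional Dirac operators on domains}, Ann. Henri Poincar\'e 18 (2017), 1371--1383.

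\bibitem{BFSV2} R. D. Benguria, S. Fournais, E. Stockmeyer, and H. Van Den Bosch, \emph{Spectral gaps of Dirac operators describing graphene quantum dots}, Math. Phys. Anal. Geom. 20 (2017), Paper No. 11.

\bibitem{Du} J. Duran, \emph{The $\overline\partial$-Robin Laplacian}, arXiv:2507.16895 (2025).

\bibitem{DMS1} J. Duran, A. Mas, and T. Sanz-Perela, \emph{A connection between quantum dot Dirac operators and $\overline\partial$-Robin Laplacians in the context of shape optimization problems}, arXiv:2507.18698 (2025).

\bibitem{DMS2} J. Duran, A. Mas, and T. Sanz-Perela, \emph{A Payne-Weinberger inequality for quantum dot Dirac operators}, arXiv:2609.02325 (2026).

\bibitem{PPW} L. E. Payne, G. P\'olya, and H. F. Weinberger, \emph{On the ratio of consecutive eigenvalues}, J. Math. and Phys. 35 (1956), 289--298.

\bibitem{Pom} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.

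\bibitem{Sp} R. P. Sperb, \emph{Maximum principles and their applications}, Academic Press, 1981.

\bibitem{Sz} G. Szeg\H{o}, \emph{Inequalities for certain eigenvalues of a membrane of given area}, J. Rational Mech. Anal. 3 (1954), 343--356.

\bibitem{Wa} G. N. Watson, \emph{A treatise on the theory of Bessel functions}, 2nd ed., Cambridge University Press, 1944.

\end{thebibliography}

\end{document}
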